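\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\alph*)}}
\newtheorem{theorem}{Theorem}
\newtheorem*{key}{Key Lemma}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{prob}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\uw}{\underline{w}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
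\title[Generic elements in word balls of $\SL_d(\Z)$]{Generic elements in word balls of $\SL_d(\Z)$: non-concentration on subvarieties for every generating set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count elements in balls of the Cayley graph of a finitely generated Zariski dense subgroup of $\SL_d(\Z)$, for any $d\geq2$ and any finite generating set. We prove that a proper algebraic subvariety contains an exponentially small proportion of the ball, at a rate which is uniform among subvarieties of bounded degree. Hence exponentially generic elements have irreducible characteristic polynomial and are Anosov automorphisms of the torus, generic pairs generate Zariski dense subgroups, and subgroups which are not Zariski dense satisfy a uniform growth gap. The non-concentration theorem also holds for $\mathrm{Sp}_{2g}(\Z)$, for the other Chevalley groups, and for some uniform lattices of each rank. The proof adapts the free systems of inverse branches which give strict pressure inequalities in one-dimensional dynamics.
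\end{abstract}

\maketitle

\section{Introduction}
\subsection{Word balls and genericity}
There are three usual ways to choose a random element of $\SL_d(\Z)$. One can run a random walk, sample a matrix of bounded norm, or sample a ball of the Cayley graph. The first two are well understood. Rivin \cite{Riv08} proved that in both of them the characteristic polynomial is generically irreducible; see also \cite{Kow08,GN11}. Random walks are known to avoid proper subvarieties with exponentially high probability \cite{BG09,Aou13}.

The third model is the natural one in geometric group theory, and it is much harder. A random walk counts words, whereas a ball counts elements, and the two weights can differ by exponential factors. Little is known about the geodesic words of $\SL_d(\Z)$, or about the distribution of its balls in finite quotients. The answer can also depend on the generating set, as it does in a product of two free groups \cite[Example 1]{GTT18}.

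Progress on word balls has come from negative curvature. Hyperbolic groups and their linear representations are treated in \cite{GTT18,CS22} by means of geodesic automata. Choi proved Farb's conjecture \cite[Conjecture 3.15]{Far06} that pseudo-Anosov classes are generic in every Cayley graph of the mapping class group \cite{Cho24}, and extended this to acylindrically hyperbolic groups \cite{Cho25}. Ding and Yang \cite{DY26} recently obtained exponential genericity in the same generality. These methods do not apply to lattices of higher rank, which are not acylindrically hyperbolic. We know of no published genericity theorem for word balls of such a lattice.

In this paper we solve the word ball version of Rivin's irreducibility problem, and of the problem of non-concentration on subvarieties, for all $d$ and all generating sets. The idea comes from the Key Lemma of Zhang \cite{Zha15} on interval maps, which builds on \cite{IRL12,LRL14}. There one shows that the average of a potential is strictly below the pressure. To this end one makes, from the orbits of the given measure, a free system of inverse branches with a bounded loss at each junction. The generating series of this system is then too large. Here the growth rate takes the place of the pressure, and a subvariety takes the place of the measure.

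\subsection{Precise statements}
Throughout, $\G\subset\SL_d$ is a connected, absolutely almost simple $\Q$-group of rank $r$, identified with its complex points. We assume that $\G$ is split over $\R$ and is an inner form of a $\Q$-split group. Examples are $\SL_d$, $\mathrm{Sp}_{2g}$, all other simple Chevalley groups, and the norm one groups of central division algebras over $\Q$ which split over $\R$. The last examples give uniform lattices in $\SL_{r+1}(\R)$.

Let $\Gamma\subset\G\cap\SL_d(\Z)$ be a finitely generated group which is Zariski dense in $\G$. It need not be a lattice. Let $S$ be a finite symmetric generating set containing $1$. Write $|g|$ for the word length, and put
\[
B_n:=S^n,\qquad \omega:=\lim_{n\to\infty}\frac1n\log\#B_n .
\]
We have $\#B_n\geq e^{\omega n}$ by submultiplicativity, and $\omega>0$ by \cite{Tit72}. A \emph{subvariety} is a Zariski closed subset of $\G$. Its \emph{degree} is the sum of the degrees of its irreducible components in the affine space $M_d(\C)$.

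\begin{theorem}\label{t:main}
For every $\delta\geq1$ there are $C,c>0$ such that for every proper subvariety $V\subset\G$ of degree at most $\delta$ and every $n\geq1$,
\[
\#(V\cap B_n)\leq Ce^{(\omega-c)n}\leq Ce^{-cn}\,\#B_n .
\]
\end{theorem}

Simplicity is needed. For the standard generators of $F_2\times F_3\subset\SL_2(\Z)\times\SL_2(\Z)$, the subvariety $\{1\}\times\SL_2$ has positive density.

\begin{theorem}\label{t:sl}
Let $\G=\SL_d$ with $d\geq2$. There are $C,c>0$ such that all but at most $Ce^{-cn}\#B_n$ elements $g\in B_n$ have the following properties.
\begin{enumerate}
\item For every $j\geq1$, the characteristic polynomial of $g^j$ is irreducible over $\Q$.
\item No eigenvalue of $g$ has modulus one.
\item The spectral radius of $g$ is at least $e^{cn}/d$.
\end{enumerate}
\end{theorem}

\subsection{Reductions}
We first explain how Theorem~\ref{t:main} gives Theorem~\ref{t:sl} and two corollaries.

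\begin{proof}[Proof of Theorem \ref{t:sl}]
A monic integer factor of the characteristic polynomial of $g^j$ has constant term $\pm1$. So if (a) fails, a product of $p$ eigenvalues of $g$ is a root of unity for some $1\leq p<d$. The same holds if (b) fails: take $p=1$ if the eigenvalue is real or if $d=2$, and $p=2$ otherwise. This root of unity has degree at most $d!$, so its order divides some $j_0=j_0(d)$. Hence $g$ lies in the proper subvariety $\{\prod_{p<d}\det(\wedge^pg^{j_0}-1)=0\}$. For (c), apply Theorem~\ref{t:main} to the hypersurfaces $\{\tr g=t\}$ with $t\in\Z$ and $|t|\leq e^{c'n}$, where $c'>0$ is small.
\end{proof}

\begin{coro}\label{c:gap}
There are $C,c>0$ such that $\#(H\cap B_n)\leq Ce^{(\omega-c)n}$ for every $n$ and every subgroup $H\subset\Gamma$ which is not Zariski dense in $\G$.
\end{coro}
\begin{proof}
Finite subgroups of $\SL_d(\Z)$ have bounded order. If $H$ is infinite, it normalizes the Lie algebra of its Zariski closure, a non-zero proper subspace of $\operatorname{Lie}\G$. The adjoint representation is irreducible, so one of its matrix coefficients vanishes on $H$ but not on $\G$. This defines a proper subvariety of bounded degree.
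\end{proof}

\begin{coro}
All but an exponentially small proportion of the pairs in $B_n\times B_n$ generate a Zariski dense subgroup of $\G$.
\end{coro}
\begin{proof}
The pairs $(g,g')$ for which $\Ad g$ and $\Ad g'$ do not generate the algebra $\End(\operatorname{Lie}\G)$ form a closed subset of $\G\times\G$. It is proper, since $\G$ has a dense subgroup on two generators \cite{Tit72}. So it lies in the zero set of a polynomial $P$ which is non-zero on $\G\times\G$. Apply Theorem~\ref{t:main} to $\{g:P(g,\cdot)|_\G=0\}$, and then to $\{g':P(g,g')=0\}$ for each remaining $g$. Torsion elements of $\Gamma$ also lie in a proper subvariety. Every remaining pair generates an infinite group which is irreducible on $\operatorname{Lie}\G$, and is therefore dense.
\end{proof}

\subsection{Proof strategy}
For $E\subset\G$ put
\[
\mu_n(E):=e^{-\omega n}\,\#(E\cap B_n),
\]
and let $\beta_n(D,\delta)$ be the supremum of $\mu_n(V)$ over the subvarieties of dimension at most $D$ and degree at most $\delta$. We say that $D$ is \emph{thin} if for every $\delta$ there is $\theta>0$ such that $\beta_n(D,\delta)\leq\exp(-n^\theta)$ for all large $n$. Since $\omega>0$, the dimension $0$ is thin.

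\begin{key}
If $1\leq D<\dim\G$ and $D-1$ is thin, then $D$ is thin.
\end{key}

Suppose this fails. We show that the offending subvariety is a coset of an algebraic subgroup. Its translates then carry $\mu_m$-mass bounded below for all $m$ in a long range $2T\leq m\leq N$. After a bounded correction their elements $h$ can be concatenated, and their total weight $\sum e^{-\omega|h|}$ is at least of order $N$. If they generated a free semigroup, the growth rate would exceed $\omega$. This is the series argument of \cite[\S5]{Zha15}; it has a well-known counterpart for Poincar\'e series \cite{DOP00}.

The new difficulty is freeness. The possible cutting points of a product fill an $r$-dimensional flat, so the ambiguity may be of order $N^r$, against a gain of only $N$. To remove it we follow each $h$ by a \emph{marker}. This is a much shorter word, made of boundedly many elements of the same cosets, and it costs only a bounded factor in weight. We show that a typical $h$ creates no earlier marker anywhere in the flat.

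\subsection{Sources and organization of the paper}
Section~\ref{s:reg} constructs a semigroup in which products behave well. It is a variant of constructions in \cite{AMS95,Ben97}, and the resulting counting bound is close to an argument of Quint \cite{Qui02}. Section~\ref{s:coset} finds the cosets, by a stabilizer argument in the spirit of \cite{LP11}. Markers are built in Section~\ref{s:mark} and decoded in Section~\ref{s:free}. The use of covolumes there is inspired by quantitative non-divergence \cite{KM98}. Section~\ref{s:key} proves the Key Lemma. Section~\ref{s:exp} improves the decay to an exponential one, using a negative moment as in \cite{EM04}. Section~\ref{s:prob} lists what remains open, and the appendix contains two effective lemmas of linear algebra.

The constants $C,c>0$ may change from line to line. They depend only on $\G,\Gamma,S$ and on the degree bound or representation under discussion, and the same goes for $O(\cdot)$ and $\asymp$. Unless stated otherwise, a representation $W$ is defined over $\Q$ and is written in a basis of a $\Gamma$-invariant lattice $W_\Z$. Norms are Euclidean. Matrix coefficients are restrictions of polynomials on $M_d(\C)$, so the norms of $g$ and $g^{-1}$ on $W$ are at most $C\|g\|^C$. For $g\in B_n$ they are at most $e^{Cn}$.

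\section{Regular elements}\label{s:reg}
The goal of this section is Proposition~\ref{p:sigma} and the counting bounds which follow from it.

By \cite{BL93,Pra94}, a Zariski dense subgroup of $\G(\R)$ contains an $\R$-regular element. So there are $\gamma\in\Gamma$, an $\R$-split maximal torus $A\ni\gamma$, and a system of positive roots with $|\alpha(\gamma)|>1$ for all $\alpha>0$. Let $U^\pm$ be the corresponding maximal unipotent subgroups. An element of the big cell $\cO:=U^-AU^+$ is written uniquely as $g=u^-(g)\,a(g)\,u^+(g)$.

For $1\leq i\leq r$, let $E_i$ be an absolutely irreducible representation over $\Q$ whose highest weight is a positive multiple of the $i$-th fundamental weight. It exists because $\G$ is a twist of the split group by a cocycle in the adjoint group, and representations of the adjoint group twist with it. Let $\xi_i\in E_i(\R)$ be a highest weight vector for $AU^+$. Let $\Delta_i(g)$ be the coefficient of $\xi_i$ in the weight decomposition of $g\xi_i$. Put
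\[
Q:=\prod_i\Delta_i,\qquad \kappa_i:=\log|\Delta_i|,\qquad \kappa:=(\kappa_1,\dots,\kappa_r).
\]
Then $\cO=\{Q\neq0\}$ and $\kappa(g)=\kappa(a(g))$. The map $\kappa:A(\R)\to\R^r$ is a proper homomorphism. For $\SL_d$ one can take the $\Delta_i$ to be the leading principal minors in an eigenbasis of $\gamma$.

\begin{prop}\label{p:sigma}
There are a semigroup $\Sigma\subset\Gamma\cap\cO$, a compact set $\Omega\subset\G(\R)$ and a finite set $F_0\subset\Gamma$ with the following properties.
\begin{enumerate}
\item If $g\in\Sigma$, then $u^\pm(g)\in\Omega$ and $|\alpha(a(g))|\geq1$ for all $\alpha>0$.
\item If $g,g'\in\Sigma$, then $\kappa(gg')=\kappa(g)+\kappa(g')+O(1)$ and $g\in u^-(gg')\,a(g)\,\Omega$.
\item For each $g\in\Gamma$ there are $f,f'\in F_0$ with $fgf'\in\Sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
{\bf 1.} Choose compact neighborhoods $\cU^\pm$ of $1$ in $U^\pm(\R)$ with $\cU^+\cU^-\subset\cO$. Choose $\tau\geq1$ with $|\alpha(a(x))|\geq1/\tau$ for all $x\in\cU^+\cU^-$ and $\alpha>0$. Let $\Sigma$ be the set of $g\in\Gamma$ such that
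\[
g\,\cU^-\subset\cU^-AU^+,\qquad \cU^+g\subset U^-A\,\cU^+,\qquad |\alpha(a(g))|\geq\tau\ \text{ for all }\alpha>0 .
\]
Then $u^\pm(g)\in\cU^\pm$, which gives (a). The two inclusions are stable under products. For $g,g'\in\Sigma$ put $x:=u^+(g)u^-(g')\in\cU^+\cU^-$. Then
\[
a(gg')=a(g)a(x)a(g'),\qquad u^-(gg')\,a(g)=g\,u^+(g)^{-1}u^-(x).
\]
So $\Sigma$ is a semigroup and (b) holds.

{\bf 2.} Let $x$ range over a compact subset of $\G(\R)$. By Zariski density and compactness, there are a finite subset of $\Gamma$ and a compact subset of $\cO$ such that $fx$ lies in the latter for some $f$ in the former. The same is true on the right.

Write $g=kak'$ in the Cartan decomposition, with $a$ dominant. Choose $f_1$ as above with $f_1k=u_1b$, where $u_1\in U^-$ and $b\in AU^+$ are bounded. The element $x:=a^{-1}bak'$ is bounded. Choose $f_2$ as above with $xf_2=u_2a_2u_3$, where the three factors are bounded. Then
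\[
f_1gf_2=u_1(au_2a^{-1})\cdot aa_2\cdot u_3 .
\]
Its unipotent factors are bounded, and $|\alpha(aa_2)|\geq c$ for $\alpha>0$. Hence for a large $j$ independent of $g$, the element $\gamma^jf_1gf_2\gamma^j$ has unipotent factors close to $1$, and all positive roots are large on its torus factor. Such an element lies in $\Sigma$. This proves (c).
\end{proof}

By (c), $\Sigma$ is Zariski dense. By (a), for $g\in\Sigma$ and real $b\in AU^+$,
\begin{equation}\label{e:reg}
\log\|g\xi_i\|=\kappa_i(g)+O(1),\qquad 0\leq\kappa_i(g)\leq C|g|,\qquad \|a(g)^{-1}b\,a(g)\|\leq C\|b\|.
\end{equation}
We call $g\in\Sigma$ a \emph{prefix} of $x$ if $x\in g\Sigma$.

\begin{coro}\label{c:count}
\begin{enumerate}
\item For each $x\in\Sigma$ and each ball of radius $t\geq1$ in $\R^r$, at most $Ct^r$ prefixes $g$ of $x$ have $\kappa(g)$ in this ball.
\item We have $\mu_n(\Gamma)\leq C(1+n)^r$.
\end{enumerate}
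\end{coro}
\begin{proof}
If $\kappa(g)$ lies in a given unit ball, Proposition~\ref{p:sigma}(b) confines $g$ to one left translate of a fixed compact set. Since $\Gamma$ is discrete, (a) follows.

By Proposition~\ref{p:sigma}(c) and \eqref{e:reg}, there is $X\subset\Sigma\cap B_{n+C}$ such that $\#X\geq c\,\#B_n/(1+n)^r$ and $\kappa(X)$ lies in a unit ball. By (a), the product map $X^j\to B_{j(n+C)}$ is at most $C^j$-to-one. Letting $j\to\infty$ gives $\#X\leq Ce^{\omega n}$, and hence (b).
\end{proof}

\section{Cosets}\label{s:coset}
We show here that a subvariety which is much heavier than those of smaller dimension is a coset.

\begin{prop}\label{p:coset}
Let $1\leq D<\dim\G$ and $\delta\geq1$, and write $\beta_m:=\beta_m(D-1,\delta^2)$. There are $C_0>0$ and a representation $W$ without non-zero fixed vectors such that the following holds. Let $V$ be irreducible, of dimension $D$ and degree at most $\delta$. Let $1\leq T\leq n$, and suppose that
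\begin{equation}\label{e:heavy}
\mu_n(V)>C_0n^r\beta_T+e^{C_0T}\beta_n .
\end{equation}
Then $V$ is a coset of a connected algebraic subgroup. Moreover, for each $w\in V\cap\Gamma$ there is a non-zero $v\in W_\Z$ with $\|v\|,\|w^{-1}v\|\leq e^{C_0T}$.
\end{prop}

We need two preliminaries. First, for each $n$ and each $g\in B_n$ we fix a word of length exactly $n$ in $S$ representing $g$. A subword of length $T$ in a given position gives a factorization $g=g_-bg_+$. We call $b\in B_T$ the \emph{block} and $(g_-,g_+)$ its \emph{context}. By Corollary~\ref{c:count}(b),
\begin{equation}\label{e:context}
\#\{\text{contexts in a given position}\}\leq Cn^{2r}e^{\omega(n-T)} .
\end{equation}
For an initial or final block, $n^{2r}$ can be replaced by $n^r$.

Second, put $\iota_k(g):=\bigoplus_{j=0}^kg^{\otimes j}$. This is a representation by integer matrices on $\Gamma$, and every polynomial of degree at most $k$ is a linear function of $\iota_k$. We say that $Z\subset V$ \emph{$k$-spans} $V$ if $\iota_k(Z)$ and $\iota_k(V)$ have the same linear span. Left and right translations preserve this property, and they preserve degrees. We use two facts from \cite{Hei83}: $\deg(V\cap V')\leq\deg V\deg V'$, and an irreducible $V$ is the common zero set of polynomials of degree at most $\deg V$. The first has the following consequence.

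\begin{lemm}\label{l:span}
Let $V$ be irreducible, of dimension $D$ and degree at most $\delta$. If $Z\subset V$ and $\mu_m(Z)>\beta_m(D-1,k\delta)$, then $Z\cap B_m$ $k$-spans $V$.
\end{lemm}
\begin{proof}
Otherwise a polynomial of degree at most $k$ vanishes on $Z\cap B_m$ but not on $V$. Its zero set in $V$ has dimension at most $D-1$ and degree at most $k\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:coset}]
{\bf 1.} Write $x\in V\cap B_n$ as $bg_+$, where $b$ is the initial block of length $T$. The elements $x$ with $\mu_T(Vg_+^{-1})\leq\beta_T$ have total $\mu_n$-mass at most $Cn^r\beta_T$. For every other $x$, Lemma~\ref{l:span} shows that $Vg_+^{-1}$ is $\delta$-spanned by elements of $B_T$. So $Vx^{-1}$ is $\delta$-spanned by boundedly many elements of $B_{2T}$. A translate of $V$ is determined by the span of its image under $\iota_\delta$. Hence $Vx^{-1}$ takes at most $e^{CT}$ values.

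By \eqref{e:heavy} with $C_0$ large, there is $Z\subset V\cap B_n$ with $\mu_n(Z)>\beta_n$ on which $L:=Vx^{-1}$ is constant. Fix $x'\in Z$. For $x\in Z$ we have $Lxx'^{-1}=L$. Thus the set $\{y\in L:Ly\subset L\}$ contains $Zx'^{-1}$, which $\delta$-spans $L$. This set is cut out in $L$ by polynomials of degree at most $\delta$, so it equals $L$. Therefore $L$ is an irreducible closed subsemigroup of $\G$, that is, a connected algebraic subgroup.

{\bf 2.} Let $w\in V\cap\Gamma$. By Part 1, the group $L=Vw^{-1}$ is $\delta$-spanned by elements of $B_{2T}$. The same argument with final blocks shows this for $w^{-1}V=w^{-1}Lw$. So the spans of $\iota_\delta(L)$ and $\iota_\delta(w^{-1}Lw)$ are rational subspaces whose primitive Pl\"ucker vectors have norm at most $e^{CT}$.

These two vectors lie in the exterior algebra of the space of matrices containing $\iota_\delta(\G)$, on which $\G$ acts by conjugation. Up to sign, $w^{-1}$ takes the first to the second. The first is not fixed by $\G$, because $L$ would otherwise be normal, of dimension strictly between $0$ and $\dim\G$. Let $W$ be the sum of the non-trivial isotypic components of this exterior algebra. Let $W_\Z$ be the projection of the integer lattice to $W$, and let $v$ be the projection of the first vector.
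\end{proof}

\section{Markers}\label{s:mark}
In Sections \ref{s:mark}--\ref{s:key} we suppose that $D-1$ is thin and $D$ is not, where $1\leq D<\dim\G$. Fix $\delta$ for which thinness of $D$ fails, and let $W$ be given by Proposition~\ref{p:coset}.

\subsection{Choice of scales}
Choose $s$ such that the entries of $Q(x)^su^-(x)^{-1}$ on $\bigwedge W$ are regular functions of $x\in\G$. Choose $k\geq\delta$ such that the entries of the following maps are given by polynomials of degree at most $k$ in $g$:
\begin{itemize}
\item the action of $g$ on $\bigwedge W$, on each $E_i$, and by conjugation on each $\End(E_i)$;
\item the action of $Q(gz)^su^-(gz)^{-1}g$ on $\bigwedge W$, for any fixed $z\in\G$.
\end{itemize}
Fix a finite set $F\subset\Sigma$ which $k$-spans $\G$. Fix $\theta\in(0,1)$ such that $\beta_m(D-1,k\delta)\leq\exp(-m^\theta)$ for large $m$. Put $J:=2^{\dim W}+1+\sum_i(\dim E_i)^2$, and
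\[
K:=n^\varepsilon,\qquad T:=\lceil K^{2/\theta}\rceil,\qquad \ell:=\lceil T^{2/\theta}\rceil,\qquad N:=\lfloor\sqrt n\rfloor .
\]
Here $\varepsilon\in(0,\theta)$ is so small that $\ell^{r(J+1)}\leq n^{1/4}$ for large $n$.

Since $D$ is not thin, there are arbitrarily large $n$ and irreducible subvarieties $V$, of dimension $D$ and degree at most $\delta$, with $\mu_n(V)\geq e^{-K}$. We fix such a pair with $n$ large. All constants below are independent of $n$ and $V$. A \emph{translate} means a set $gVg'$ with $g,g'\in\Gamma$. By Lemma~\ref{l:span}, a subset $Z$ of a translate $k$-spans it provided that
\begin{equation}\label{e:spans}
\mu_m(Z)>e^{-K^2}\ \text{ for some }m\geq T,\qquad\text{or}\qquad \mu_\ell(Z)>e^{-T^2}.
\end{equation}

\begin{lemm}\label{l:X}
For $2T\leq m\leq N$ there is a set $X_m\subset\Sigma\cap B_m$ with $\mu_m(X_m)\geq c$. It is covered by a family $\cV_m$ of at most $e^{3K}$ translates, each of $\mu_m$-mass at least $e^{-3K}$.
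\end{lemm}
\begin{proof}
Let $T\leq m\leq N$. Call a translate \emph{heavy} if its $\mu_m$-mass is at least $e^{-2K}$, and let $Y$ be the union of the heavy translates. Cut each $x\in V\cap B_n$ into $\lfloor n/m\rfloor$ blocks of length $m$ and a remainder. A block with context $(g_-,g_+)$ lies in $g_-^{-1}Vg_+^{-1}$. By \eqref{e:context}, the elements $x$ with a block outside $Y$ have mass at most $Cn^{2r+1}e^{-2K}\leq e^{-K}/2$. Therefore
\[
e^{-K}/2\leq Cn^r\mu_m(Y)^{\lfloor n/m\rfloor}.
\]
Since $n/m\geq\sqrt n$ and $K\leq n^{1/4}$, this forces $\mu_m(Y)\geq1/2$.

Two distinct translates meet in a set of $\mu_m$-mass at most $e^{-K^2}$. So the union of $\lceil e^{3K}\rceil$ heavy translates would have mass at least $e^K-Ce^{6K-K^2}$. This contradicts Corollary~\ref{c:count}(b). Hence there are at most $e^{3K}$ heavy translates.

Now let $2T\leq m\leq N$, and apply the above to $m-2\max_{F_0}|f|$. Choose $f,f'\in F_0$ such that $fgf'\in\Sigma$ for a proportion at least $(\#F_0)^{-2}$ of the elements $g$ counted in $Y$. Let $X_m$ consist of these products $fgf'$, and let $\cV_m$ consist of the corresponding translates of the heavy ones.
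\end{proof}

The members of $\cV_\ell$ satisfy \eqref{e:heavy} with $\ell$ in place of $n$. So all translates are cosets of connected groups of dimension $D$, and the last assertion of Proposition~\ref{p:coset} applies to each $w\in X_\ell$. For such $w$ we fix $V(w)\in\cV_\ell$ containing it.

\subsection{The subspace attached to a word}
For a rational subspace $R\subset W$ of dimension $p$, let $[R]\in\bigwedge^pW_\Z$ be its primitive Pl\"ucker vector, defined up to sign. For $w\in\Gamma$, let $\cov_w(R)$ be the covolume of the lattice
\[
\{(v,w^{-1}v):v\in R\cap W_\Z\}\subset W\oplus W
\]
in its real span.

\begin{lemm}\label{l:R}
There are $\cW\subset X_\ell$ with $\mu_\ell(\cW)\geq c$, an integer $p$, and a number $\rho$ with $T\leq\rho\leq T(\log n)^{\dim W}$, such that each $w\in\cW$ has a rational subspace $R(w)$ of dimension $p$ with the following properties.
\begin{enumerate}
\item $R(w)$ is not $\G$-invariant.
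\item $\cov_w(R(w))\leq e^{p\rho}$.
\item $\cov_w(R)\geq c\,e^{\rho\log n}$ for every other rational subspace $R$ of dimension $p$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $R_t$ be the span of the vectors $v\in W_\Z$ with $\|(v,w^{-1}v)\|\leq\exp(T(\log n)^t)$. We have $R_1\neq0$ by Proposition~\ref{p:coset}. So $R_t=R_{t+1}$ for some $1\leq t\leq\dim W$. Pass to a subset of $X_\ell$ on which $t$ and $p:=\dim R_t$ are constant. Put $R(w):=R_t$ and $\rho:=T(\log n)^t$.

Assertion (b) is Hadamard's inequality. For $R$ as in (c), the successive minima of the lattice are at least $1$. The last one exceeds $e^{\rho\log n}$, because $R\not\subset R_{t+1}$. So Minkowski's second theorem gives (c).

If $R(w)$ is invariant, then $\G$ acts non-trivially on it, and both parts of Lemma~\ref{l:cramer} give $\|w^{-1}\|\leq e^{C\rho}$. There are at most $e^{C\rho}$ such integer matrices. Since $\ell\geq T^2$, their $\mu_\ell$-mass tends to $0$ as $n\to\infty$. We discard them.
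\end{proof}

\subsection{Construction of the markers}
\begin{lemm}\label{l:marker}
For each $\uw=(w_1,\dots,w_J)\in\cW^J$ there are $f_1,\dots,f_J\in F$ such that:
\begin{enumerate}
\item the real span of the vectors
\[
v_j(\uw):=f_1w_1\cdots f_{j-1}w_{j-1}f_j\,[R(w_j)],\qquad 1\leq j\leq J,
\]
contains a $\G(\R)$-invariant subspace on which the action is non-trivial;
\item for each $i$, the set $f_1V(w_1)\cdots f_JV(w_J)$ spans $\End(E_i)$.
\end{enumerate}
\end{lemm}
\begin{proof}
We choose the $f_j$ from left to right. In the first $2^{\dim W}+1$ steps, we choose $f_j$ so that $v_j$ is outside the span $Y$ of the preceding vectors, whenever this is possible. At some step it is impossible. As $F$ $k$-spans $\G$, the space $Y$ then contains the whole orbit $\G(\R)[R(w_j)]$. This orbit is not a single point, by Lemma~\ref{l:R}(a). So (a) holds.

Next we spend $(\dim E_i)^2$ steps on each $i$. Let $Y\subset\End(E_i)$ be the span of the product formed so far, and write $V(w_j)=Lw_j$. The span of $YfLw_j$ is of larger dimension than $Y$, unless $YfLf^{-1}\subset Y$. If this inclusion holds for all $f\in F$, it holds for all $f\in\G$. The conjugates of $L$ generate $\G$, so in that case $Y\G\subset Y$. Since $Y$ contains an invertible matrix, Burnside's theorem gives $Y=\End(E_i)$. Thus we can increase the dimension at each step until it is full, and it then stays full.
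\end{proof}

Fix such a choice for each $\uw$. The \emph{marker} of $\uw$ is
\[
M(\uw):=f_1w_1\cdots f_Jw_J\in\Sigma .
\]
We have $|M(\uw)|\leq J\ell+C$ and $\|v_j(\uw)\|\leq e^{C\ell}$. Most markers are in general position, in the following sense.

\begin{lemm}\label{l:generic}
There is $C_1$ such that for all $i$, all $\psi\in E_i^*(\R)$ and all $u\in E_i(\R)$,
\[
\mu_\ell^{\otimes J}\big\{\uw\in\cW^J:\ |\psi M(\uw)u|<e^{-C_1\ell}\|\psi\|\,\|u\|\big\}\leq e^{-T}.
\]
\end{lemm}
\begin{proof}
Suppose not. On a subset of mass at least $e^{-2T}$, all the $f_j$ and all the $V_j:=V(w_j)$ are constant. A \emph{line} is the set of its points with all coordinates but one prescribed. Repeatedly delete any non-empty line whose free coordinate ranges over a set of $\mu_\ell$-mass at most $e^{-3T}$. Each line is deleted at most once, so the total loss is at most $C\ell^{rJ}e^{-3T}<e^{-2T}$. Hence some tuples survive. By \eqref{e:spans}, every surviving line in direction $j$ $k$-spans $V_j$.

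By descending induction on $j$, the span in $\End(E_i)$ of the surviving markers contains
\[
f_1w_1\cdots f_jw_j\,f_{j+1}V_{j+1}\cdots f_JV_J
\]
for each surviving $\uw$. So this span is $\End(E_i)$, by Lemma~\ref{l:marker}(b). By Lemma~\ref{l:cramer}(a), a matrix $X$ of norm one with $\psi Xu=\|\psi\|\|u\|$ is a combination of boundedly many surviving markers, with coefficients at most $e^{C\ell}$. This is impossible if $C_1$ is large.
\end{proof}

\section{A nearly free system}\label{s:free}
This section proves Proposition~\ref{p:free}, our substitute for freeness. Its statement involves a short list of test covectors, which we choose first.

\begin{lemm}\label{l:phi}
There is a set $\Phi$ of at most $e^{4K}$ pairs $(i,\varphi)$, with $0\neq\varphi\in E_i^*(\R)$, which has the following property. Let $V'\in\cV_m$ for some $2T\leq m\leq N$, let $h\in V'\cap\Gamma$, and let $Z\subset V'\cap hB_{2T}$ be a set which $k$-spans $V'$. Then for every $i$ and every $\eta\in\Gamma$ there are $(i,\varphi)\in\Phi$ and $\tilde h\in Z$ with
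\[
\|\varphi\tilde h\eta\|\geq e^{-CT}\|\varphi h\| .
\]
\end{lemm}
\begin{proof}
Fix $i$, and fix a translate $V'$ for which such $h$ and $Z$ exist. The group $L':=h^{-1}V'$ does not depend on $h\in V'$. The real span $\fA$ of $L'(\R)$ in $\End(E_i)$ is a unital algebra. It is spanned by $h^{-1}Z$, hence by integer matrices of norm at most $e^{CT}$. Lemma~\ref{l:algebra} gives invariant subspaces $Y_1,\dots,Y_q\subset E_i^*(\R)$ and a non-zero integer covector $\psi$. Fix $h_0\in V'\cap\Gamma$, and put into $\Phi$ one non-zero covector $\varphi_j\in Y_jh_0^{-1}$ for each $j$. In total this gives at most $CNe^{3K}\leq e^{4K}$ pairs.

For any $h,Z$ as in the statement, $h_0^{-1}h\in L'$, so $\varphi_jh\in Y_j$. By Lemmas~\ref{l:algebra} and~\ref{l:cramer}(a), $\psi$ is a combination of boundedly many covectors $\varphi_j\tilde h/\|\varphi_jh\|$ with $\tilde h\in Z$, and the coefficients are at most $e^{CT}$. The covector $\psi\eta$ is non-zero and integral, so $\|\psi\eta\|\geq1$. The lemma follows.
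\end{proof}

A \emph{triple} is $(h,\uw,y)$ with $h\in\bigcup_mX_m$, $\uw\in\cW^J$ and $y\in\Sigma$. Its \emph{product} is $hM(\uw)y\in\Sigma$. We call it \emph{aligned} if
\begin{equation}\label{e:aligned}
|\varphi\,hM(\uw)y\,\xi_i|\geq e^{-C_1\ell}\|\varphi h\|\,\|y\xi_i\|\qquad\text{for all }(i,\varphi)\in\Phi .
\end{equation}

\begin{prop}\label{p:free}
There is $C_2$ with the following property. Call $(h,z)\in\Sigma^2$ \emph{exceptional} if $hz$ is the product of an aligned triple $(h',\uw',y')$ such that
\begin{equation}\label{e:early}
\kappa_i(h')<\kappa_i(h)-C_2\ell\qquad\text{for some }i .
\end{equation}
Then for every $z\in\Sigma$ and $2T\leq m\leq N$,
\[
\mu_m\{h\in X_m:(h,z)\text{ is exceptional}\}<e^{-K}.
\]
\end{prop}

\begin{proof}
Suppose that the bound fails for some $z$ and $m$. In Part 1 we find a set of exceptional $h$ in which every block can be varied. In Parts 2 and 3 we show that the subspaces attached to the early marker do not move when a block is varied. In Part 4 we contradict Lemma~\ref{l:phi}.

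\medskip
{\bf 1.} For each exceptional $h$, fix a triple $(h',\uw',y')$ and an index $i$ as in the statement. Write $M(\uw')=f'_1w'_1\cdots f'_Jw'_J$, and put
\[
g_j:=h'f'_1w'_1\cdots f'_{j-1}w'_{j-1}f'_j .
\]
Both $g_j$ and $g_jw'_j$ are prefixes of $hz$, of length $O(N)$. By the pigeonhole principle there is a set $\cE$ of exceptional $h$, with $\mu_m(\cE)\geq e^{-5K}$, such that:
\begin{itemize}
\item $\cE$ lies in one translate $V'\in\cV_m$, and $i$ is constant on $\cE$;
\item each of the vectors $\kappa(h)$, $\kappa(g_j)$, $\kappa(g_jw'_j)$ stays in a unit ball as $h$ ranges over $\cE$.
\end{itemize}

Cut the words of length $m$ into consecutive blocks, the first of length in $[T,2T)$ and the others of length $T$. A \emph{$t$-class} is the set of elements of $\cE$ whose $t$-th block has a given context. Repeatedly delete any non-empty class whose blocks form a set of mass at most $e^{-6K}$. Here mass refers to $\mu_{T'}$, where $T'$ is the length of the block. By \eqref{e:context}, the total loss is at most $CN^{2r+1}e^{-6K}<e^{-5K}$.

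We keep the name $\cE$ for the non-empty set which survives. By \eqref{e:spans}, \emph{every non-empty class now $k$-spans $V'$.}

\medskip
{\bf 2.} For $h\in\cE$ and $1\leq j\leq J$ put
\[
R_j(h):=h^{-1}g_j\,R(w'_j)\subset W .
\]
We construct a polynomial in $h$ which detects this subspace. Fix $h_*\in\cE$, and let $a_j$ and $a'_j$ be the values of $a(g_j)$ and $a(g_jw'_j)$ at $h_*$. Put $\pi(h):=u^-(hz)^{-1}h$. By Proposition~\ref{p:sigma}(b) and Part 1, there is a fixed compact set $\Omega'\subset\G(\R)$ such that
\begin{equation}\label{e:frames}
g_j^{-1}h\in\Omega'a_j^{-1}\pi(h),\qquad (g_jw'_j)^{-1}h\in\Omega'{a'_j}^{-1}\pi(h)\qquad(h\in\cE).
\end{equation}
Let $I_j:W\to W\oplus W$ be the map $v\mapsto(a_j^{-1}v,{a'_j}^{-1}v)$, and define
\[
\Pi_j(h):=\Big(\frac{Q(hz)}{Q(h_*z)}\Big)^{s}\,{\textstyle\bigwedge^p}\big(I_j\circ\pi(h)\big).
\]
By the choice of $k$, the map $\Pi_j$ is a linear function of $\iota_k(h)$. For $h\in\cE$, the scalar factor has modulus $\asymp1$, by Proposition~\ref{p:sigma}(b). So \eqref{e:frames} gives
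\[
\|\Pi_j(h)[R]\|\asymp\cov_{w'_j}(g_j^{-1}hR)
\]
for every rational subspace $R$ of dimension $p$. By Lemma~\ref{l:R}, for $h\in\cE$,
\begin{equation}\label{e:gap}
\|\Pi_j(h)[R]\|\ \begin{cases}\leq Ce^{p\rho}&\text{if }R=R_j(h),\\ \geq c\,e^{\rho\log n}&\text{otherwise.}\end{cases}
\end{equation}
As $\rho\geq T$ and $n$ is large, a bound $\|\Pi_j(h)[R]\|\leq e^{CT+p\rho}$ is therefore enough to force $R=R_j(h)$.

\medskip
{\bf 3.} We prove by induction on $t$ that each $R_j$ is constant on every $t$-class.

Let $h,\tilde h$ be in the same $1$-class, so that $\tilde hh^{-1}\in B_{4T}$. Then $\pi(\tilde h)=b\,\pi(h)$, where
\[
b:=u^-(\tilde hz)^{-1}\,\tilde hh^{-1}\,u^-(hz)=a(\tilde hz)u^+(\tilde hz)\,\big(a(hz)u^+(hz)\big)^{-1}.
\]
The first expression gives $\|b\|\leq e^{CT}$, and the second gives $b\in AU^+$. By \eqref{e:reg}, both $a_j^{-1}ba_j$ and ${a'_j}^{-1}ba'_j$ have norm at most $e^{CT}$. Hence
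\[
\|\Pi_j(\tilde h)[R_j(h)]\|\leq e^{CT}\|\Pi_j(h)[R_j(h)]\|\leq e^{CT+p\rho},
\]
and so $R_j(\tilde h)=R_j(h)$.

Assume the claim for $t$, and let $h,\tilde h$ be in the same $(t+1)$-class. Let $(g_-,g_+)$ be the context of the $t$-th block of $h$. The elements of the $t$-class of $h$ are $h_l=g_-b_lg_+$ with $b_l\in B_{2T}$, and the $b_l$ $k$-span $g_-^{-1}V'g_+^{-1}$. We also have $\tilde h=g_-\tilde bg_+$ with
\[
\tilde b\in B_{4T}\cap g_-^{-1}V'g_+^{-1}.
\]
By Lemma~\ref{l:cramer}(a), $\iota_k(\tilde b)=\sum_l\lambda_l\iota_k(b_l)$ with $\sum_l|\lambda_l|\leq e^{CT}$. Multiplying by $\iota_k(g_-)$ and $\iota_k(g_+)$, we obtain
\[
\Pi_j(\tilde h)=\sum_l\lambda_l\,\Pi_j(h_l).
\]
By the induction hypothesis, $R_j(h_l)=R_j(h)$ for all $l$. So \eqref{e:gap} gives $\|\Pi_j(\tilde h)[R_j(h)]\|\leq e^{CT+p\rho}$, and again $R_j(\tilde h)=R_j(h)$.

\medskip
{\bf 4.} Fix $h\in\cE$, and let $Z$ be its class for the last block. Then $Z\subset V'\cap hB_{2T}$, and $Z$ $k$-spans $V'$. Let $\tilde h\in Z$ have the triple $(\tilde h',\tilde\uw',\tilde y')$. Put
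\[
\eta:=h^{-1}h',\qquad \tilde\eta:=\tilde h^{-1}\tilde h' .
\]
The equality $R_j(h)=R_j(\tilde h)$ says that
\[
\tilde\eta^{-1}\eta\,v_j(\uw')=\pm v_j(\tilde\uw')\qquad(1\leq j\leq J).
\]
The $v_j$ are integer vectors of norm at most $e^{C\ell}$. By Lemma~\ref{l:cramer}(a), the norm of $\tilde\eta^{-1}\eta$ on the span of the $v_j(\uw')$ is at most $e^{C\ell}$. Lemmas~\ref{l:marker}(a) and~\ref{l:cramer}(b) then give
\begin{equation}\label{e:rigid}
\|\tilde\eta^{-1}\eta\|\leq e^{C\ell}.
\end{equation}

Let $(i,\varphi)\in\Phi$, where $i$ is the index fixed in Part 1. The triple of $\tilde h$ is aligned and has product $\tilde hz$. Therefore
\[
\|\varphi\tilde h'\|\,\|\tilde y'\xi_i\|\leq e^{C_1\ell}|\varphi\tilde hz\xi_i|\leq e^{C\ell}\|\varphi h\|\,\|z\xi_i\| .
\]
By Proposition~\ref{p:sigma}(b), \eqref{e:reg} and \eqref{e:early},
\[
\log\|z\xi_i\|-\log\|\tilde y'\xi_i\|=\kappa_i(\tilde h')-\kappa_i(\tilde h)+O(\ell)\leq(C-C_2)\ell .
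\]
Since $\tilde h\eta=\tilde h'\,\tilde\eta^{-1}\eta$, these two estimates and \eqref{e:rigid} yield
\[
\|\varphi\tilde h\eta\|\leq e^{(C-C_2)\ell}\|\varphi h\|
\]
for all $\tilde h\in Z$ and all $(i,\varphi)\in\Phi$. Here $C$ does not depend on $C_2$. For large $C_2$ this contradicts Lemma~\ref{l:phi}.
\end{proof}

\section{Proof of the Key Lemma}\label{s:key}
We now run the series argument. Call a triple $(h,\uw,y)$ \emph{good} if it is aligned and the pair $(h,M(\uw)y)$ is not exceptional.

\begin{proof}[Proof of the Key Lemma]
{\bf 1.} Most triples are good. Fix $y\in\Sigma$ and $2T\leq m\leq N$. For each $h$, Lemma~\ref{l:generic} shows that the $\uw$ violating \eqref{e:aligned} have mass at most $e^{4K-T}$. For each $\uw$, Proposition~\ref{p:free} shows that the $h\in X_m$ giving an exceptional pair have mass at most $e^{-K}$. Both $\mu_m(X_m)$ and $\mu_\ell(\cW)$ are at least $c$. Hence
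\begin{equation}\label{e:good}
\mu_m\otimes\mu_\ell^{\otimes J}\{(h,\uw)\in X_m\times\cW^J:(h,\uw,y)\text{ is good}\}\geq c .
\end{equation}

{\bf 2.} Each $x\in\Sigma$ is the product of at most $C\ell^{r(J+1)}$ good triples. Indeed, let two good triples with first entries $h,h'$ have product $x$. Neither gives an exceptional pair, so $|\kappa_i(h)-\kappa_i(h')|\leq C_2\ell$ for all $i$. By Corollary~\ref{c:count}(a) there are at most $C\ell^r$ choices for $h$. Given $h$, the element $f_1w_1$ is a prefix of $h^{-1}x$ of length $O(\ell)$. So there are at most $C\ell^r$ choices for $w_1$ and $f_1$. The same holds for each later $w_j$ and $f_j$, and these data determine $y$.

{\bf 3.} Put $\sigma:=\omega+1/N$ and $P:=\sum_{y\in\Sigma}e^{-\sigma|y|}$. Then $0<P<\infty$, because $\sigma>\omega$. The product $x$ of a triple satisfies $|x|\leq|h|+J\ell+C+|y|$. Since $|h|\leq N$ and $\ell\leq N$, we obtain
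\[
e^{-\sigma|x|}\geq c\,e^{-\sigma|y|}\,e^{-\omega J\ell}\sum_{m:\,h\in X_m}e^{-\omega m}.
\]
Sum this over all good triples. By Part 2 and \eqref{e:good},
\[
C\ell^{r(J+1)}P\ \geq\ c\,(N-2T)\,P .
\]
But $\ell^{r(J+1)}\leq n^{1/4}$ and $N-2T\geq\sqrt n/2$. This is a contradiction for large $n$, so $D$ is thin.
\end{proof}

\section{Exponential decay}\label{s:exp}
By the Key Lemma, every $D<\dim\G$ is thin. We deduce a large deviation bound for the growth of vectors, and then Theorem~\ref{t:main}.

\begin{prop}\label{p:ld}
Let $W$ be a representation without non-zero fixed vectors. There are $C,c>0$ such that for every unit vector $v\in W(\R)$ and all $t\geq0$, $n\geq1$,
\[
\mu_n\{g:\|gv\|\leq e^t\}\leq Ce^{Ct-cn}.
\]
\end{prop}
\begin{proof}
{\bf 1.} We first work at one large scale $n$. Let $\fA$ be the real span of $\G(\R)$ in $\End(W)$. As $\G$ is split over $\R$, the space $W(\R)$ is a direct sum of absolutely irreducible non-trivial summands. The algebra $\fA$ maps onto the endomorphisms of each summand. Consider a summand in which $v$ has a component of largest norm. By Lemma~\ref{l:cramer}(b), for each $g_1\in\Gamma$ there is $X\in\fA$ with
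\[
\|X\|\leq C,\qquad \|g_1Xv\|\geq c\|g_1\|^{c_1},
\]
where $c_1>0$ is a constant.

Let $T:=\lfloor\zeta n\rfloor$ with $0<\zeta<1/4$. Write $g\in B_n$ as $g_1g_2$, where $g_2$ is the final block of length $T$. Fix $g_1$. By Lemma~\ref{l:cramer}(a), the elements $g_2\in B_T$ with
\[
\|g_1g_2v\|<e^{-CT}\|g_1\|^{c_1}
\]
cannot span $\fA$, if $C$ is large. So they lie in a proper subvariety of bounded degree, and by thinness their $\mu_T$-mass is at most $\exp(-T^{\theta'})$ for some $\theta'>0$.

For a small constant $c_2>0$, at most $Ce^{\omega n/4}$ integer matrices $g_1$ have $\|g_1\|\leq e^{c_2n}$. Choose $\zeta$ with $C\zeta<c_1c_2/2$, and sum over $g_1$. We find $\theta\in(0,1)$ such that, for all large $n$ and all unit vectors $v$,
\[
\mu_n\{g:\|gv\|<e^{cn}\}\leq\exp(-n^\theta).
\]

{\bf 2.} Put $\vartheta:=n^{\theta/2-1}$. Since $\|gv\|\geq e^{-Cn}$ for all $g\in B_n$,
\[
e^{-\omega n}\sum_{g\in B_n}\|gv\|^{-\vartheta}\leq Cn^r\exp(-cn^{\theta/2})+\exp(-n^\theta+Cn^{\theta/2}).
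\]
Fix $n_0$ for which the right side is at most $1/2$, and fix the corresponding $\vartheta$. Cut words of length $n$ into blocks of length $n_0$, and apply this inequality to the blocks from right to left. We get
\[
e^{-\omega n}\sum_{g\in B_n}\|gv\|^{-\vartheta}\leq C2^{-n/n_0}\qquad\text{for all }n\geq1 .
\]
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We show by induction on $D<\dim\G$ that $\beta_n(D,\delta)$ decays exponentially for each $\delta$. This is clear for $D=0$. Assume it for $D-1$. It is enough to consider an irreducible $V$ of dimension $D$ and degree at most $\delta$. Put $T:=\lceil\zeta n\rceil$, where $\zeta>0$ is small.

If \eqref{e:heavy} fails, then by the induction hypothesis
\[
\mu_n(V)\leq Cn^re^{-cT}+Ce^{C_0T-cn}.
\]
If \eqref{e:heavy} holds, Proposition~\ref{p:coset} gives, for each $w\in V\cap B_n$, a non-zero $v\in W_\Z$ with $\|v\|\leq e^{C_0T}$ and $\|w^{-1}v\|\leq e^{C_0T}\|v\|$. There are at most $e^{CT}$ such vectors $v$, and $B_n$ is symmetric. So Proposition~\ref{p:ld} gives
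\[
\mu_n(V)\leq Ce^{CT-cn}.
\]
The constants do not depend on $V$ or $\zeta$. For small $\zeta$, both bounds decay exponentially.
\end{proof}

\section{Remaining problems}\label{s:prob}
Our assumptions on the $\Q$-form of $\G$ serve to provide the rational representations $E_i$. Their rationality is used in Lemma~\ref{l:phi}, where an integer covector cannot be shorter than $1$. For an outer form some of these representations are missing, and the proof does not apply.

\begin{prob}
Does Theorem~\ref{t:main} hold for every finitely generated Zariski dense subgroup of a complex simple group?
\end{prob}

For random walks and norm balls, the generic Galois group is also known \cite{Riv08,Kow08,GN11}. Failure to have full Galois group is not a Zariski closed condition, so Theorem~\ref{t:main} does not settle this by itself.

\begin{prob}
In word balls of $\SL_d(\Z)$, is the Galois group of the characteristic polynomial generically the full symmetric group?
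\end{prob}

\appendix
\section{Effective linear algebra}
Both lemmas below give bounds which are polynomial in the size of the data.

\begin{lemm}\label{l:cramer}
\begin{enumerate}
\item Let $H\geq2$, and consider a set of vectors in $\Z^\nu$ of norm at most $H$. Every vector $v$ in their span is a combination of at most $\nu$ of them, with coefficients of modulus at most $H^C\|v\|$. Here $C=C(\nu)$.
\item For each representation $W$ there is $C$ with the following property. If $Y\subset W(\R)$ is an invariant subspace on which $\G(\R)$ acts non-trivially, then $\|g\|\leq C\|g|_Y\|^C$ for all $g\in\G(\R)$.
\end{enumerate}
\end{lemm}
\begin{proof}
Part (a) is Cramer's rule, since a non-zero integer minor has modulus at least $1$. For (b), the Cartan decomposition reduces us to $g=\exp X$ with $X$ in the closed positive chamber. The space $Y$ has a non-zero dominant weight $\lambda$, taken from the finite set of weights of $W$. The root system is irreducible, so $\lambda$ has positive coordinates in the basis of simple roots. Hence $\log\|g|_Y\|\geq\lambda(X)\geq c\|X\|$.
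\end{proof}

\begin{lemm}\label{l:algebra}
Let $\fA\subset M_\nu(\R)$ be a unital algebra, acting on row vectors, and spanned by integer matrices of norm at most $H\geq2$. There are non-zero invariant subspaces $Y_1,\dots,Y_q$, with $q\leq\nu$, and a non-zero $\psi\in\Z^\nu$ with the following property. For any unit vectors $u_j\in Y_j$, we can write
\[
\psi=\sum_ju_jZ_j\qquad\text{with }Z_j\in\fA,\quad\|Z_j\|\leq H^{C},
\]
where $C=C(\nu)$.
\end{lemm}
\begin{proof}
Let $X=(X_1,\dots,X_{\nu^2})$ be integer matrices of norm at most $H$ spanning $\fA$. The radical of $\fA$ is the kernel of the trace form. By Cramer's rule it is spanned by integer matrices of norm at most $H^C$. It is nilpotent, so its annihilator $Y\subset\R^\nu$ is non-zero. By Cramer's rule again, $Y$ contains a non-zero integer vector $\psi$ of norm at most $H^C$.

The module $Y$ is semisimple; write it as a direct sum of irreducible modules $Y_j$. For each unit vector $u_j\in Y_j$, the map $Z\mapsto u_jZ$ from $\fA$ to $Y_j$ is onto. By compactness of the unit spheres, the conclusion holds with some finite bound $t$ in place of $H^C$.

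Let $t(X,\psi)$ be the infimum of the bounds for which suitable invariant subspaces exist. Its graph is first-order definable in the ordered field $\R$, without parameters. By the Tarski--Seidenberg theorem, it is described by sign conditions on finitely many integer polynomials $P(X,\psi,t)$, which depend only on $\nu$. The fiber of the graph over our $(X,\psi)$ is a single point. This point must be a root of some $P(X,\psi,\cdot)$ which is not identically zero, since otherwise all the signs would be constant near it. That polynomial has integer coefficients of modulus at most $H^C$. So $t(X,\psi)\leq1+H^C$.
\end{proof}

\end{document}
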